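\documentclass{amsart}

\usepackage{amsthm, amssymb, amsmath, amscd}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\theoremstyle{definition}
\newtheorem{define}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\Cl}{\mathcal{C}}
\newcommand{\Q}{\mathcal{Q}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\Ex}{\mathbf{E}}
\newcommand{\KL}{\mathrm{KL}}
\newcommand{\red}{\mathrm{red}}
\newcommand{\abs}{\mathrm{abs}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}

\begin{document}
\title{The Baum--Connes conjecture for groups with rapid decay}
\author{Claude}
\date{Autonomous unpublished manuscript}

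\begin{abstract}
We prove the Baum--Connes conjecture for every countable group with property (RD), and more generally for every countable group with subexponential decay. No geometric hypothesis is made on the group. If such a group is torsion-free, it follows that its reduced $C^*$-algebra has no nontrivial idempotents and that its reduced analytic surgery group vanishes. The main step is to show that Lafforgue's assembly map is an isomorphism for every unconditional completion of every countable group.
\end{abstract}

\maketitle

\section*{Introduction}
\noindent
Lafforgue's work on Banach $KK$-theory \cite{Laf} leads to the following theorem:
\begin{quote}
A discrete group satisfies the Baum--Connes conjecture if it has property (RD) and acts properly by isometries on a uniformly locally finite, weakly geodesic, strongly bolic space.
\end{quote}
The purpose of this paper is to delete the second hypothesis.

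Recall that a countable group $\Gamma$ has property (RD), or rapid decay, if there are a length function and a polynomial $P$ such that $\|f\|_\red\leq P(r)\|f\|_2$ for all $f\in\C[\Gamma]$ supported in the ball of radius $r$; see \cite{Jol,Cha}. A weaker bound is enough for us. We say that $\Gamma$ has \emph{subexponential decay} (cf.\ \cite{EPT}) if for each finite $S\subseteq\Gamma$ and each $\delta>0$ there is a constant $C$ such that
\begin{equation}\label{SD}
\|f\|_\red\leq Ce^{\delta r}\|f\|_2\qquad\text{whenever }r\geq 1\text{ and }\operatorname{supp}f\subseteq S^r.
\end{equation}

\begin{thmA}
If the countable group $\Gamma$ has subexponential decay, in particular if it has property (RD), then the Baum--Connes assembly map
$$\mu_\red:K_*^\Gamma(\underline{E}\Gamma)\to K_*(C^*_\red(\Gamma))$$
is an isomorphism.
\end{thmA}

Some hypothesis on $\Gamma$ is needed: the recent preprints \cite{OAI1,OAI2} give torsion-free groups for which $\mu_\red$ is not injective, respectively not surjective. Thus, like the Haagerup property \cite{HK}, rapid decay is a condition from harmonic analysis which by itself rules out these failures.

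Our starting point is the paper \cite{DG1} of Deeley and Goffeng. For a Banach algebra completion $\A(\Gamma)$ of $\C[\Gamma]$, they construct a geometric surgery group and an exact sequence
$$\begin{CD}
K_0(B\Gamma) @>>> K_0(\A(\Gamma)) @>>> \mathcal{S}_0^{geo}(\Gamma,\A)\\
@AAA @. @VVV\\
\mathcal{S}_1^{geo}(\Gamma,\A) @<<< K_1(\A(\Gamma)) @<<< K_1(B\Gamma).
\end{CD}$$
For the reduced completion, this group is the analytic surgery group of Higson and Roe \cite{DG3}, the home of the higher $\rho$-invariants. The vanishing result that ends \cite{DG1} assumes that assembly is an isomorphism. One therefore wants to know for which groups and completions this assumption holds. We settle the question for Lafforgue's assembly map, which is defined when the completion is \emph{unconditional}, that is, when the norm of a function depends monotonically on its absolute value.

\begin{thmB}
Let $\Gamma$ be a countable group, $\A(\Gamma)$ an unconditional completion and $B$ a separable $\Gamma$-$C^*$-algebra. Then Lafforgue's assembly map
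$$\mu_\A^B:K_*^{top}(\Gamma;B)\to K_*(\A(\Gamma,B))$$
is an isomorphism.
\end{thmB}

The closest earlier result is Lafforgue's proof of this statement for his class $\mathcal{C}'$, which contains the groups with a strongly bolic action and hence, by \cite{MY}, the hyperbolic groups. The passage from Theorem B to Theorem A follows his argument. The completion $\ell^1(\Gamma)$ is the subject of the Bost conjecture, and traces of idempotents over it are treated for all groups in \cite{OAI3}. For Theorem A, however, we need a much larger completion, whose elements need not be summable.

Lafforgue deforms Kasparov's $\gamma$-element to $1$, and the geometry of the group is used both to construct $\gamma$ and to deform it. We do not construct a $\gamma$-element. Instead, the Bott periodicity theorem of Higson, Kasparov and Trout \cite{HKT,HK} reduces Theorem B to the vanishing of the Euler class of the regular representation. For an amenable group, an almost invariant unit vector in $\ell^2(\Gamma)$ makes this class vanish. For a general group, we replace the trivial representation by a complex of Banach spaces with one-dimensional homology. Its states record where a walk on $\Gamma$ has been during roughly the last $n$ units of time. To such a record one can attach a unit vector $\xi$ equivariantly.

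The difficulty is that $\xi$ must almost commute with the differential. In degree $k$ the commutator has size $\sqrt{k}\,\|\xi'\|/n$, where $\|\xi'\|$ is a nuclear norm of the derivative, and the degrees that matter are $k\lesssim n$. So we need $\|\xi'\|=o(\sqrt n)$. Since there are only $e^{O(n)}$ paths of length $n$, an argument from statistical estimation gives $\|\xi'\|=O(\sqrt{n/\log n})$. This logarithm is the source of the small parameter in the proof. The idea of playing the number of path-like configurations against a gain in high degree is one we associate with the work on the Bass conjectures \cite{OAI3,OAI4}; no result of those papers is used.

\subsection*{The content of the paper}
Section \ref{secprelim} recalls Lafforgue's formalism, defines the Euler map and introduces the norm on exterior powers that produces the factor $\sqrt k$. In Section \ref{secclouds} we construct $\xi$, and in Section \ref{seccomplex} we construct the complex. These are combined in Section \ref{seceuler}, whose main result, Theorem \ref{euler}, says that the Euler map vanishes. Theorem B is deduced in Section \ref{secassembly}. Section \ref{secRD} contains the proof of Theorem A, including its twisted form, and the consequences for idempotents and surgery groups.

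\section{Preliminaries}\label{secprelim}

All groups are countable and discrete, and all $C^*$-algebras are separable. The identity of $\Gamma$ is written $o$. The projective tensor product is written $\otimes_\pi$.

\subsection{Unconditional completions}

\begin{define}[cf.\ \cite{Laf}]
A Banach algebra completion $\A(\Gamma)$ of $\C[\Gamma]$ is unconditional if $|f_1|\leq|f_2|$ implies $\|f_1\|_\A\leq\|f_2\|_\A$. For a Banach space $\X$, we let $\A(\Gamma,\X)$ be the space of functions $v:\Gamma\to\X$ such that $g\mapsto\|v(g)\|$ belongs to $\A(\Gamma)$, with the resulting norm.
\end{define}

The finitely supported functions are dense in $\A(\Gamma,\X)$. Given finitely many bounded operators $Z_s$ on $\X$, indexed by elements $s\in\Gamma$, unconditionality gives
\begin{equation}\label{uncond}
\Big\|\sum_s Z_s\,v(s^{-1}\,\cdot\,)\Big\|\leq\Big\|\sum_s\|Z_s\|\,s\Big\|_\A\|v\|,\qquad v\in\A(\Gamma,\X).
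\end{equation}
If $B$ is a $\Gamma$-$C^*$-algebra, then $\A(\Gamma,B)$ is a Banach algebra under twisted convolution. We write
$$K^\A_*(B):=K_*(\A(\Gamma,B)).$$

\begin{theorem}[{\cite[Sections 1.5--1.7]{Laf}}]\label{laf}
The functor $K_*^\A$ extends to the Kasparov category $KK^\Gamma$. There is a natural transformation $\mu^B_\A:K_*^{top}(\Gamma;B)\to K_*^\A(B)$, which is an isomorphism when $B$ is proper. If $\|f\|_\red\leq\|f\|_\A=\|f^*\|_\A$ on $\C[\Gamma]$, then its composition with $K_*^\A(B)\to K_*(B\rtimes_\red\Gamma)$ is the Baum--Connes assembly map of \cite{BCH}.
\end{theorem}

\begin{lemma}\label{formal}
The functor $K_*^\A$ takes every equivariant extension to a six-term exact sequence, commutes with closures of increasing unions, and factors through equivariant $E$-theory.
\end{lemma}

\begin{proof}
A function with values in $B/J$ can be lifted pointwise with at most twice the norm. Hence $\A(\Gamma,-)$ preserves extensions. It also takes a dense increasing union of subalgebras to a dense increasing union of closed subalgebras. This proves the first two assertions. By Theorem \ref{laf}, $K_*^\A$ is homotopy invariant and equivariantly stable. A half-exact functor with these two properties factors through the category $E_\Gamma$ of \cite{GHT}; this is the universal property of $E$-theory, see \cite{BD}.
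\end{proof}

\subsection{The Euler map}

Let $\Cl$ be the complex Clifford $C^*$-algebra generated by anticommuting self-adjoint unitaries $\omega$ and $c_a$, $a\in\Gamma$. The group fixes $\omega$ and acts by $g(c_a)=c_{ga}$. For $v\in\R[\Gamma]$ put $c(v)=\sum v_ac_a$, so that $c(v)^2=\|v\|_2^2$. Let $\vartheta$ be the automorphism that changes the sign of every generator.

\begin{define}
Let $\Q:=\{f\in C_0(\R,\Cl): f(-t)=\vartheta f(t)\}$. The Euler map is the equivariant homomorphism
$$\mathfrak{e}:C_0(\R)\to\Q,\qquad \mathfrak e(f)(t)=f(t\omega).$$
\end{define}

Suppose that $B$ is unital. Put $A:=\A(\Gamma,\Cl\otimes B)$ and
$$\Q[A]:=\{f\in C_0(\R,A):f(-t)=\vartheta f(t)\}.$$
We call a continuous map $G:\R\to GL_m(A)$ \emph{admissible} if $G(t)-it$ is bounded and $\vartheta G(t)=-G(-t)$. It then defines a class
$$[G]:=[G(t)(\omega+it)^{-1}]\in K_1(\Q[A]).$$
This class is additive under direct sums. It is constant along continuous families of admissible maps for which $G(t)-it$ is uniformly bounded.

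\begin{lemma}\label{reduction}
Suppose that $[T\omega+it]=0$ for every unital $B$ and every finitely supported $T\in\A(\Gamma,M_m(B))$ with $\|T^2-1\|\leq 1/100$. Then $\mathfrak e\otimes\mathrm{id}_B$ induces the zero map on $K_*^\A$ for every $B$.
\end{lemma}

\begin{proof}
Note that $T\omega+it$ is invertible, since $(T\omega+it)(T\omega-it)=T^2+t^2$. By suspension and split exactness, it is enough to consider $K_1^\A$ and unital $B$. The natural maps
$$\A(\Gamma,C_0(\R,B))\to C_0(\R,\A(\Gamma,B))\quad\text{and}\quad\A(\Gamma,\Q\otimes B)\to\Q[A]$$
are isomorphisms on $K$-theory. For the first, apply the five lemma to the cone extension. For the second, apply it to the extension given by evaluation at $t=0$.

By Bott periodicity, $K_1(C_0(\R,\A(\Gamma,B)))$ is generated by the loops $(T+it)(1+it)^{-1}$ with $T^2=1$. We may replace $T$ by a close finitely supported approximation. The Euler map sends this loop to
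$$(T+it\omega)(1+it\omega)^{-1}=(T\omega+it)(\omega+it)^{-1},$$
whose class is zero by assumption.
\end{proof}

\subsection{A norm on exterior powers}\label{subsecext}

Let $V$ be a complex $\ell^1$-space, equipped with some equivalent norm. We call $(u_1,\dots,u_k)\in V^k$ a \emph{frame} if
$$\sum_{i=1}^k|\ell(u_i)|^2\leq k\|\ell\|^2\qquad\text{for all }\ell\in V^*.$$
Let $\bigwedge^kV$ be the $\ell^1$-space on the exterior monomials. We give it the norm whose unit ball is the closed absolutely convex hull of the products $u_1\wedge\dots\wedge u_k$ of frames. Any $k$ vectors of norm at most $1$ form a frame, and the vectors of a frame have norm at most $\sqrt k$. So this norm is equivalent to the $\ell^1$-norm.

\begin{lemma}\label{exterior}
Let $u\in V$, $\ell\in V^*$ and let $Z$ be a bounded operator on $V$. On $\bigwedge^kV$,
\begin{enumerate}
\item exterior multiplication by $u$ has norm at most $\|u\|$;
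\item contraction with $\ell$ has norm at most $\sqrt{ek}\,\|\ell\|$;
\item $\bigwedge^kZ$ has norm at most $\|Z\|^k$, and the derivation induced by $Z$ has norm at most $ek\|Z\|$.
\end{enumerate}
\end{lemma}

\begin{proof}
Adjoining a unit vector to a frame gives a frame, which proves (1).

For (2), note that $U(k)$ acts on frames and changes their products by scalars of modulus one. We may thus assume that $\ell(u_i)=0$ for $i\geq2$. The contraction is then $\ell(u_1)\,u_2\wedge\dots\wedge u_k$, and $|\ell(u_1)|\leq\sqrt k\|\ell\|$. For $k\geq 2$, the vectors $u_2,\dots,u_k$ become a frame after multiplication by $\sqrt{(k-1)/k}$. So their product has norm at most $(k/(k-1))^{(k-1)/2}\leq\sqrt e$.

An operator of norm at most one takes frames to frames, which gives the first part of (3). The second part is Cauchy's estimate for $z\mapsto\bigwedge^k(1+zZ)$ on the circle $|z|=1/(k\|Z\|)$.
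\end{proof}

\section{Clouds}\label{secclouds}

In this section and the next, $\Gamma$ is generated by a finite symmetric set $S$ containing $o$. We write $|a|$ for the word length and $\dist(a,a')=|a^{-1}a'|$. The group acts on measures and on $\ell^2(\Gamma)$ by left translation.

\begin{define}
A cloud is a finitely supported positive measure $\nu$ on $\Gamma$ with total mass in $[1/400,1]$. Its length is the least $r$ for which there is a path $o=a_0,a_1,\dots,a_r$, with $a_{i-1}^{-1}a_i\in S$, that visits every point of the support of $\nu$.
\end{define}

Translation by an element of $S$ changes the length by at most one. Given an integer $n$, we define
$$\ell_a(a'):=\max(0,25n-\dist(a,a')),\qquad f_a(y):=\sum_{a'}\ell_a(a')y(a'),\qquad y\in\ell^1(\Gamma).$$
Note that $f_{sa}(sy)=f_a(y)$. The goal of this section is the following result.

\begin{prop}\label{xi}
Let $\eta>0$. For all sufficiently large $n$ there are a finite set $I\subseteq\Gamma$ and a polynomial map $\Xi:\R^I\to\R[\Gamma]$ with the following properties. Put $f(y)=(f_a(y))_{a\in I}$ and $\xi(y)=\Xi(f(y))$. Then, for every positive measure $y$ of mass at most $1$,
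\begin{enumerate}
\item $\|\xi(sy)-s\xi(y)\|_2\leq\eta$ for $s\in S$;
\item $\|\xi(y)\|_2\geq 9/10$ if $\|y-\nu\|_1\leq n^{-2}$ for some cloud $\nu$ of length at most $n$;
\item $\sum_{a\in I}\|(\partial_a\Xi)(f(y))\|_2\leq\eta\sqrt n$.
\end{enumerate}
\end{prop}

Fix $b>0$ with $e^{b/800}\geq2|S|$. In this section $C$ denotes constants that depend only on $|S|$ and $b$. Let $X=S^{20n}$. For $f\in\R^X$, let $\pi_f$ be the probability measure on $X$ proportional to $e^{bf_a}$. The map $f\mapsto\sqrt{\pi_f}$ is of the kind used by Besson, Courtois and Gallot \cite{BCG}. We will approximate it, near the clouds, by a map that satisfies (3).

We use the relative entropy $\KL(\pi\|\pi')=\sum\pi\log(\pi/\pi')$ and the standard inequality $\|\sqrt\pi-\sqrt{\pi'}\|_2^2\leq\KL(\pi\|\pi')$. We also use Hoeffding's lemma: $\log\Ex e^Z\leq l^2/8$ if $Z$ has mean zero and takes values in an interval of length $l$. It gives
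\begin{equation}\label{klformula}
\KL(\pi_f\|\pi_{f+g})=\log\sum_a\pi_f(a)e^{bg_a}-b\sum_a\pi_f(a)g_a\leq\tfrac12b^2\|g\|_\infty^2.
\end{equation}

The first lemma combines Barron's bound on the cumulative risk of Bayes prediction \cite{Bar,YB} with the first term of the Hoeffding decomposition.

\begin{lemma}\label{bayes}
Let $\mathcal P$ be a finite nonempty set of strictly positive probability measures on $X$. Let $1\leq j_0<j_1$ be integers, and put
$$H=\sum_{j_0\leq j<j_1}\frac1j,\qquad R(f)=\log|\mathcal P|+j_1\min_{\pi\in\mathcal P}\KL(\pi_f\|\pi).$$
There is a smooth map $\Xi^0$ from $\R^X$ to the unit ball of $\ell^2(X,\R)$ such that
$$\|\Xi^0(f)-\sqrt{\pi_f}\|_2^2\leq\frac{R(f)}{j_0H},\qquad\sum_{a\in X}\|\partial_a\Xi^0(f)\|_2\leq b\sqrt{R(f)/H}.$$
\end{lemma}

\begin{proof}
Let $q_j=|\mathcal P|^{-1}\sum_{\pi\in\mathcal P}\pi^{\otimes j}$, a probability measure on $X^j$. Define the unit vector
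$$Z_j(a_1,\dots,a_j)=\big(q_{j+1}(a_1,\dots,a_j,\,\cdot\,)/q_j(a_1,\dots,a_j)\big)^{1/2}\in\ell^2(X,\R).$$
It is symmetric in its arguments and does not depend on $f$. Now let $a_1,a_2,\dots$ be independent with law $\pi_f$, and put
$$\Xi_j(f)=\Ex Z_j,\qquad r_j=\Ex\|Z_j-\sqrt{\pi_f}\|_2^2.$$
The chain rule for relative entropy, and the inequality $q_{j_1}\geq|\mathcal P|^{-1}\pi^{\otimes j_1}$ for $\pi\in\mathcal P$, give
\begin{equation}\label{risk}
\sum_{0\leq j<j_1}r_j\leq\sum_{0\leq j<j_1}\Ex\,\KL(\pi_f\|Z_j^2)=\KL(\pi_f^{\otimes j_1}\|q_{j_1})\leq R(f).
\end{equation}

Fix $j\geq1$ and let $z(a)=\Ex(Z_j\mid a_1=a)-\Ex Z_j$. We have $\partial_a\log\pi_f(a')=b(\delta_{aa'}-\pi_f(a))$. By the symmetry of $Z_j$, it follows that
$$\partial_a\Xi_j(f)=bj\,\pi_f(a)z(a).$$
The sum $z(a_1)+\dots+z(a_j)$ has orthogonal terms. It is the orthogonal projection of $Z_j-\Ex Z_j$ onto the sums of functions of one variable. Therefore $j\,\Ex\|z(a_1)\|_2^2\leq\Ex\|Z_j-\Ex Z_j\|_2^2\leq r_j$, and
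$$\sum_a\|\partial_a\Xi_j(f)\|_2=bj\,\Ex\|z(a_1)\|_2\leq b\sqrt{jr_j}.$$
Also $\|\Xi_j(f)-\sqrt{\pi_f}\|_2^2\leq r_j$. Define $\Xi^0=\sum_{j_0\leq j<j_1}\Xi_j/(jH)$. This is a convex combination, so both assertions follow from Jensen's inequality and \eqref{risk}.
\end{proof}

Put $\rho=n^{-1/4}$. We say that $f\in\R^X$ is \emph{close to} a cloud $\nu$ if $\nu$ has length at most $5n$ and $|f_a-f_a(\nu)|\leq4\rho$ for all $a\in X$.

\begin{lemma}\label{net}
There is a set $\mathcal P$ as above, with $\log|\mathcal P|\leq Cn$, such that
$$\min_{\pi\in\mathcal P}\KL(\pi_f\|\pi)\leq Cn^{-1/2}$$
whenever $f$ is close to a cloud.
\end{lemma}

\begin{proof}
Suppose that $f$ is close to $\nu$. Summation by parts along a path gives
$$\nu=m_0\delta_o+\sum_{i=1}^{5n}m_i(\delta_{a_i}-\delta_{a_{i-1}}),\qquad 1\geq m_0\geq m_1\geq\dots\geq m_{5n}\geq 0.$$
For $i\geq1$, round $m_i$ at random to $\lfloor nm_i\rfloor/n$ or to the next multiple of $1/n$. Round $m_0$ in the same way to a multiple of $1/n^2$. Make the choices independent and preserve the means. Call the resulting signed measure $\nu'$.

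Let $\mathcal P$ consist of all measures $\pi_{f(\nu')}$ that can arise in this way. There are at most $|S|^{5n}$ paths, $2^{6n}$ monotone sequences $(\lfloor nm_i\rfloor)_{i\geq 1}$, $2^{5n}$ choices of rounding, and $n^2+2$ rounded values of $m_0$. Hence $\log|\mathcal P|\leq Cn$.

The function $\ell_a$ is $1$-Lipschitz and bounded by $25n$. So $f_a(\nu')-f_a(\nu)$ is a sum of independent variables of mean zero, of which $5n$ range over intervals of length at most $1/n$ and one over an interval of length at most $25/n$. By Hoeffding's lemma,
$$\log\Ex\, e^{b(f_a(\nu')-f_a(\nu))}\leq C/n\qquad\text{for each }a\in X.$$
Now apply Jensen's inequality to the logarithm in \eqref{klformula}:
$$\Ex\,\KL(\pi_f\|\pi_{f(\nu')})\leq\KL(\pi_f\|\pi_{f(\nu)})+C/n\leq 8b^2\rho^2+C/n.$$
Some outcome $\nu'$ satisfies the same bound.
\end{proof}

\begin{proof}[Proof of Proposition \ref{xi}]
Apply Lemma \ref{bayes} to the set $\mathcal P$ of Lemma \ref{net}, with $j_0=n$ and $j_1=\lfloor n^{3/2}\rfloor$. For large $n$ we have $H\geq\frac13\log n$. If $f$ is close to a cloud $\nu$, then $R(f)\leq Cn$.

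Let $\pi^\nu$ be the probability measure on the whole of $\Gamma$ proportional to
$$\exp\Big(-b\sum_{a'}\nu(a')\dist(a,a')\Big).$$
If $|a|\geq20n$ and $|a'|\leq5n$, then $\dist(a,a')-|a'|\geq|a|/2$. So the weight at such an $a$ is at most $(2|S|)^{-|a|}$ times the weight at $o$. Thus $\pi^\nu$ is well defined and has mass at most $2^{-20n}$ outside $X$. Its normalized restriction to $X$ is $\pi_{f(\nu)}$. Together with \eqref{klformula}, this shows that
\begin{equation}\label{xizero}
\|\Xi^0(f)-\sqrt{\pi^\nu}\|_2\leq\frac{C}{\sqrt{\log n}},\qquad\sum_a\|\partial_a\Xi^0(f)\|_2\leq C\sqrt{\frac n{\log n}}
\end{equation}
whenever $f$ is close to $\nu$. Note that $\pi^{s\nu}=s\pi^\nu$.

Next we cut off $\Xi^0$. Let $w(a)=\min(1,\max(0,1-n^{-3}(|a|-21n)))$, and let $I$ be the support of $w$. For $f\in\R^I$, put
$$\Delta(f)=\inf_\nu\Big(\frac{\operatorname{length}(\nu)}n+\frac1\rho\max_{a\in I}w(a)|f_a-f_a(\nu)|\Big),$$
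where $\nu$ runs over all clouds. Define
$$\Xi^1(f)=\min\big(1,\max(0,3-\Delta(f))\big)\,\Xi^0(f|_X).$$
This is a locally Lipschitz map. We check the three properties for it.

If $\Delta(f)<4$, then $f|_X$ is close to a cloud. The function $\Delta$ is $\rho^{-1}$-Lipschitz for the supremum norm, so $\sum_a|\partial_a\Delta|\leq n^{1/4}$ almost everywhere. By \eqref{xizero},
\begin{equation}\label{xione}
\sum_a\|\partial_a\Xi^1\|_2\leq C\sqrt{n/\log n}+n^{1/4}\qquad\text{almost everywhere on }\R^I.
\end{equation}

Let $y$ be positive of mass at most $1$ and let $s\in S$. We have $|w(sa)-w(a)|\leq n^{-3}$ and $0\leq f_a(y),f_a(\nu)\leq25n$. Replacing $\nu$ by $s\nu$ gives $|\Delta(f(sy))-\Delta(f(y))|\leq2/n$ for large $n$. If $\Delta(f(y))\geq4$, then $\Xi^1$ vanishes at both points. Otherwise there is a cloud $\nu$ such that $f(y)|_X$ is close to $\nu$ and $f(sy)|_X$ is close to $s\nu$. In either case,
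$$\|\Xi^1(f(sy))-s\,\Xi^1(f(y))\|_2\leq C/\sqrt{\log n}.$$

Under the hypothesis of (2), we have $\Delta(f(y))\leq1+25n^{-3/4}\leq2$. Then \eqref{xizero} gives $\|\Xi^1(f(y))\|_2\geq1-C/\sqrt{\log n}$.

So for large $n$ the map $\Xi^1$ satisfies (1)--(3) with room to spare. Mollify it, which preserves \eqref{xione}, and approximate the result in $C^1([0,25n]^I)$ by a polynomial map $\Xi$.
\end{proof}

\section{The particle complex}\label{seccomplex}

The construction depends on four parameters, chosen in this order: a small $\eta>0$, a large integer $n$ (with $\Xi$ as in Proposition \ref{xi}), a large integer $M$, and a large $\kappa\geq1$. Constants implied by $O(\cdot)$ may depend on $\eta$, $n$ and $\Xi$. They never depend on $M$, on $\kappa$ or on the degree $k$.

\subsection{Definition of the complex}

For $u\in\ell^1(\Gamma)$, let $\|u\|_0$ be the supremum of $|\sum\ell(a)u(a)|$ over all $1$-Lipschitz functions $\ell:\Gamma\to\C$ with $|\ell|\leq25n$. This norm is translation invariant, and $\frac12\|u\|_1\leq\|u\|_0\leq25n\|u\|_1$. Let $V=\ell^1(\Gamma\times\{1,\dots,n\})$, with basis $\psi_{a,j}$ and norm
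$$\|u\|=\sum_{j=1}^n(2-j/n)\,\|u(\,\cdot\,,j)\|_0.$$
Then $\|\psi_{s,1}-\psi_{o,1}\|\leq2$ for $s\in S$. The functional $\psi_{a',j}\mapsto\ell_a(a')$ has norm at most $1$, and we write $\iota_a$ for contraction with it.

Introduce commuting variables $x_*$ and $x_{a,j}$, where $a\in\Gamma$ and $1\leq j\leq n$. Let $Y_k$ be the set of monomials of degree $M-k$ in these variables. We view $y\in Y_k$ as a configuration of $M-k$ particles. A particle either has a position $a$ and an age $j$, or lies in the reservoir $*$. We also write $y$ for the measure on $\Gamma$ in which each particle outside the reservoir has mass $1/M$. In this way $f_a(y)$ and $\xi(y)$ are defined for $y\in Y_k$.

\begin{define}
The particle complex is the graded Banach space
$$E=\bigoplus_{k=0}^ME_k,\qquad E_k=\ell^1\big(Y_k,\textstyle\bigwedge^kV\big),$$
where $\bigwedge^kV$ has the norm of Subsection \ref{subsecext}. We let $\gamma=(-1)^k$ be its grading and $\tau$ the isometric action of $\Gamma$ by translation of positions.
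\end{define}

Thus $E$ is a completion of the part of total degree $M$ in the graded commutative algebra on the even variables $x$ and the odd variables $\psi$. Its norm is equivalent to the $\ell^1$-norm on monomials. Put
$$\phi(a)=\min\Big(1,\max\Big(0,1-\frac{|a|-n}{\kappa M^2}\Big)\Big).$$
Define odd derivations $d$, $h_0$ and $h_1$ by the following formulas; each is zero on the generators not listed for it:
\begin{gather*}
d\psi_{a,j}=x_{a,j}-x_*,\qquad h_1x_{a,j}=(1-\phi(a))\psi_{a,j},\\
h_0x_{a,j}=\psi_{a,j}-\psi_{a,j+1},\qquad h_0x_*=-\frac{\psi_{o,1}}{16n}.
\end{gather*}
Here $\psi_{a,n+1}=0$; below, $x_{a,n+1}=x_*$. Let
$$h=h_0+\kappa h_1,\qquad D=d+h,\qquad N=D^2=dh+hd.$$
These are bounded operators on $E$, and $d$ commutes with $\tau$. The even derivation $N$ is given by
\begin{align*}
Nx_{a,j}&=x_{a,j}-x_{a,j+1}+\kappa(1-\phi(a))(x_{a,j}-x_*),\qquad Nx_*=\frac{x_*-x_{o,1}}{16n},\\
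N\psi_{a,j}&=\psi_{a,j}-\psi_{a,j+1}+\kappa(1-\phi(a))\psi_{a,j}+\frac{\psi_{o,1}}{16n}.
\end{align*}
Write $N=N_x+N_\psi$ for the commuting parts that act on the even and on the odd variables. The operator $-N_x$ generates a Markov semigroup on $\ell^1(Y_k)$ in which the particles move independently, as follows.
\begin{enumerate}
\item A particle in the reservoir moves to $(o,1)$ at rate $1/(16n)$.
\item Any other particle ages at rate $1$, and passes from age $n$ to the reservoir.
\item A particle at position $a$ is also sent to the reservoir at rate $\kappa(1-\phi(a))$. This rate is zero when $|a|\leq n$.
\end{enumerate}

\begin{lemma}\label{ground}
For large $M$, $\|e^{-tN_\psi}\|\leq e^{-tk/(4n)}$ on $\bigwedge^kV$ for $t\geq 0$. As $t\to\infty$, the contractions $e^{-tN}$ converge in norm to a rank one idempotent $\Pi_0$ of even degree, with range in $E_0$. It satisfies
$$D\Pi_0=\Pi_0D=0\qquad\text{and}\qquad\Pi_0\tau_g=\Pi_0\quad(g\in\Gamma).$$
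\end{lemma}

\begin{proof}
We estimate the terms of $N_\psi$ on $V$. The shift in age has norm at most $1-1/(2n)$. The rank one term has norm at most $1/(8n)$, since $|\sum u|\leq\|u\|/(25n)$ and $\|\psi_{o,1}\|\leq50n$. The function $\kappa(1-\phi)$ is nonnegative and $M^{-2}$-Lipschitz, so multiplication by $e^{-t\kappa(1-\phi)}$ has norm at most $1+25nt/M^2\leq e^{t/(8n)}$. The Lie product formula now gives $\|e^{-tN_\psi}\|\leq e^{-t/(4n)}$ on $V$. The first assertion follows from Lemma \ref{exterior}(3).

The vector $\varpi=\frac1{17}(16x_*+\frac1n\sum_jx_{o,j})$ satisfies $N\varpi=0$. Each even generator differs from $\varpi$ by an element of $dV$, and $N$ commutes with $d$. So $e^{-tN}$ converges to the algebra endomorphism $\Pi_0$ that sends every even generator to $\varpi$ and every odd generator to $0$. Its range is $\C\varpi^M$, and $\Pi_0\tau_g=\Pi_0$. Finally, $D$ is odd and commutes with $\Pi_0$, so it vanishes on this line.
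\end{proof}

\subsection{Position operators}

Let $\hat f_a$ be the even derivation that multiplies both $x_{a',j}$ and $\psi_{a',j}$ by $\ell_a(a')/M$ and kills $x_*$. These operators commute, so we may define
$$\hat\xi_g=\Xi_g\big((\hat f_a)_{a\in I}\big),$$
where $\Xi_g$, $g\in\Gamma$, are the components of $\Xi$. Only finitely many components are nonzero. Write $\partial_*$ for differentiation with respect to $x_*$.

\begin{lemma}\label{commutators}
For $s\in S$, the following identities hold on $E_k$, with errors measured in operator norm:
\begin{align}
\hat\xi_g&=\xi_g(y)+O(k/M),\label{c1}\\
[d,\hat\xi_g]&=-\frac1M\sum_{a\in I}(\partial_a\Xi_g)(f(y))\,x_*\iota_a+O(k^{3/2}/M^2),\label{c2}\\
[h,\hat\xi_g]&=O(1),\label{c3}\\
\tau_sh\tau_s^{-1}-h&=\frac{\psi_{o,1}-\psi_{s,1}}{16n}\,\partial_*+O(1).\label{c4}
\end{align}
\end{lemma}

\begin{proof}
The part of $\hat f_a$ acting on the even variables is multiplication by $f_a(y)$. The other part is $O(k/M)$ by Lemma \ref{exterior}(3). Since $k\leq M$, we have $\hat f_a=O(1)$, and \eqref{c1} follows.

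A commutator of derivations can be computed on generators. This gives
$$[d,\hat f_a]=-\frac{x_*\iota_a}M,\qquad[h_0,\hat f_a]=\frac{\ell_a(o)}{16nM}\,\psi_{o,1}\partial_*,\qquad[h_1,\hat f_a]=0.$$
By Lemma \ref{exterior}, the first commutator is $O(\sqrt k/M)$ and the second is $O(1)$. The Leibniz rule gives \eqref{c3}. For \eqref{c2}, apply the Leibniz rule to each monomial of $\Xi_g$, and replace the remaining factors $\hat f_a$ by $f_a(y)$. The error is $O(k/M)\cdot O(\sqrt k/M)$. Multiplication by $x_*$ does not change the measure $y$, so the functions $f_a(y)$ commute with $x_*\iota_{a'}$. The main terms therefore add up as claimed.

The main term in \eqref{c4} is exactly $\tau_sh_0\tau_s^{-1}-h_0$. The contribution of $\kappa h_1$ is $O(1/M)$, since $\kappa|\phi(s^{-1}a)-\phi(a)|\leq M^{-2}$.
\end{proof}

\subsection{A second norm}

The vector $\xi(y)$ vanishes on many configurations. The particle dynamics leads to configurations where it does not, unless it is interrupted by many translations. We build this fact into a norm, as Rota and Strang do for the joint spectral radius \cite{RS}.

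Let $\chi(y)=\min(1,\|\xi(y)\|_2^2)$, and let $Q_t=e^{-t(N_x+\chi)}$. This is a positive contraction on $\ell^1(Y_k)$.

\begin{define}
A word with $j$ steps and duration $t$ is an operator on $\ell^1(Y_k)$ of the form
$$W=\exp\Big(\frac t6-\frac{tk}{8n}-j\Big)\,Q_{t_j}\tau_{s_j}Q_{t_{j-1}}\cdots\tau_{s_1}Q_{t_0},$$
where $s_i\in S$, $t_i\geq0$ and $t_0+\dots+t_j=t$.
\end{define}

\begin{lemma}\label{words}
For $n$ large and then $M$ large, uniformly in $\kappa$ and $k$, every word of duration $6n$ has norm at most $1$.
\end{lemma}

\begin{proof}
If $j\geq n$ or $k\geq2n$, the scalar factor is at most $1$ and we are done. So assume that $j<n$ and $k<2n\leq M/2$. Start the particles in any configuration, and translate all of them by $s_i$ at time $t_0+\dots+t_{i-1}$. They remain independent. Let $y_t$ be the configuration at time $t$. By the Feynman--Kac formula, it suffices to prove that
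\begin{equation}\label{FK}
\Ex\exp\Big(-\int_0^{6n}\chi(y_t)\,dt\Big)\leq e^{-n}.
\end{equation}

Fix $t\in[3n,6n]$. Let $\nu$ be the contribution to the mean measure $\Ex y_t$ of the particles that have visited the reservoir by time $t$. The rest of $\Ex y_t$ has mass at most the probability that a Poisson variable of mean $3n$ is less than $n$. For large $n$ this is at most $n^{-2}$. If $i$ translations have occurred by time $t$, then $\nu$ is supported on the path
$$o,\quad s_i,\quad s_is_{i-1},\quad\dots,\quad s_i\cdots s_1,$$
which has length less than $n$. For the same reason, rule (3) never affects a particle that has visited the reservoir.

We now bound the mass of $\nu$ from below. The expected time for a particle to reach the reservoir is at most $n$. So with probability at least $1/2$ it visits the reservoir during $[t-3n,t-n]$. Given the first such visit, its next departure falls in $[t-n/2,t]$ with probability at least
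$$e^{-5/32}(1-e^{-1/32})\geq1/50.$$
By Markov's inequality, it is then still outside the reservoir at time $t$ with probability at least $1/2$. There are at least $M/2$ particles, so $\nu$ has mass at least $1/400$.

Thus $\nu$ is a cloud of length at most $n$, and Proposition \ref{xi}(2) gives $\chi(\Ex y_t)\geq 0.81$. By independence, each $f_a(y_t)$ has variance $O(1/M)$. Since $\chi$ is a Lipschitz function of finitely many of these variables,
$$\Ex|\chi(y_t)-\chi(\Ex y_t)|=O(M^{-1/2}).$$
Hence $\int_{3n}^{6n}\chi(y_t)\,dt\geq2n$ outside an event of probability $O(M^{-1/2})$. The left side of \eqref{FK} is therefore at most $e^{-2n}+O(M^{-1/2})$, which proves \eqref{FK} for large $M$.
\end{proof}

Let $\X$ be a Banach space. For $v\in E_k\otimes_\pi\X=\ell^1(Y_k,\bigwedge^kV\otimes_\pi\X)$, let $|v|$ be the function $y\mapsto\|v(y)\|$, and define
$$\tn v=\sup_W\big\|W|v|\big\|_1,$$
where the supremum is over all words.

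\begin{prop}\label{norm}
For parameters as in Lemma \ref{words}, with $M$ large, the following statements hold for the norm $\tn\cdot$.
\begin{enumerate}
\item $\|v\|\leq\tn v\leq e^n\|v\|$, and $|v|\leq|v'|$ implies $\tn v\leq\tn{v'}$.
\item The operators $x_*$, $\partial_*/M$ and $\tau_s$, $s\in S$, have norm at most $3$ between the relevant spaces $\ell^1(Y_k)$.
\item If $\chi'\geq\chi$ is a bounded real function on $Y_k$, then $N+\chi'$ is invertible on $E_k\otimes_\pi\X$. Its inverse has norm at most $8/(1+k/n)$.
\end{enumerate}
\end{prop}

\begin{proof}
A product of words is a word. A word of duration greater than $6n$ factors as $W'W''$ with $W'$ of duration $6n$. By Lemma \ref{words}, the supremum may therefore be restricted to durations at most $6n$. This proves (1).

If $W$ is a word, so is $e^{-1}W\tau_s$. This gives (2) for $\tau_s$. For the other two operators, compare $\|W\delta_y\|_1$ and $\|W\delta_{x_*y}\|_1$, where $W$ has the same times and steps in both degrees and has duration at most $6n$. The scalar factors differ by a factor of at most $e^{3/4}$. One extra particle changes $\chi(y_t)$ by $O(1/M)$, so the Feynman--Kac expectations differ by a factor $e^{O(1/M)}$. For large $M$ the ratio thus lies in $[1/3,3]$. Since $\|W|v|\|_1=\sum_y|v|(y)\|W\delta_y\|_1$, this proves (2).

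For (3), Lemma \ref{ground} and the Feynman--Kac formula give
$$|e^{-t(N+\chi')}v|\leq e^{-tk/(4n)}Q_t|v|.$$
As $e^{t/6-tk/(8n)}Q_t$ is a word, it follows that $\tn{e^{-t(N+\chi')}v}\leq e^{-t/6-tk/(8n)}\tn v$. Now integrate over $t\geq0$.
\end{proof}

\begin{remark}
By Proposition \ref{norm}(1), the error terms in Lemma \ref{commutators} have the same order for the new norm. For the main terms the factor $e^n$ would be too large, and we will use part (2) instead.
\end{remark}

\section{Vanishing of the Euler map}\label{seceuler}

\begin{theorem}\label{euler}
For every countable group $\Gamma$, every unconditional completion $\A(\Gamma)$ and every $\Gamma$-$C^*$-algebra $B$, the map
$$(\mathfrak e\otimes\mathrm{id}_B)_*:K_*^\A(C_0(\R)\otimes B)\to K_*^\A(\Q\otimes B)$$
is zero.
\end{theorem}

The proof occupies this section. Let $B$ and $T=\sum T_ss$ be as in Lemma \ref{reduction}. Choose a finite symmetric set $S\ni o$ containing the supports of $T$ and $T^2$. The norm of $\A(\Gamma)$ restricts to an unconditional norm on the subgroup generated by $S$. The algebra $A$ formed from this subgroup is a subalgebra of the one formed from $\Gamma$. So we may assume that $S$ generates $\Gamma$.

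\subsection{A family of invertible operators}

Let $\X$ be the Hilbert module $(\Cl\otimes B)^m$, with its isometric action $\alpha$ of $\Gamma$. Put
$$\EE=\bigoplus_{k=0}^M\EE_k,\qquad\EE_k=\A(\Gamma,E_k\otimes_\pi\X),$$
with the sum of the norms of the summands. This is a right $A$-module under twisted convolution. The operators on $E$, and the elements of $\Cl$ and of $M_m(B)$, act pointwise on $\EE$; these three actions commute with each other. Define
$$(U_sv)(g)=(\tau_s\otimes\alpha_s)\,v(s^{-1}g),\qquad\hat T=\sum_sT_sU_s,\qquad\hat c=\sum_g\hat\xi_g\otimes c_g.$$
All of these operators are $A$-linear, and $T\mapsto\hat T$ is multiplicative. The element $\omega$ commutes with $\hat T$ and anticommutes with $\hat c$. For $\lambda\geq1$ and $p,q\in[0,1]$, put
$$P=p\,\hat T\omega+q\,\hat c,\qquad L(\lambda,p,q)=\lambda D+\gamma P.$$
Then
\begin{equation}\label{square}
L^2=\lambda^2N+p^2\hat T^2+q^2\hat c^2+pq\,\omega[\hat T,\hat c]+\lambda\gamma[P,D].
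\end{equation}
Given $\sigma>0$, conjugation by the operator that is $\sigma^k$ on $\EE_k$ fixes $P$ and $N$, and replaces $D$ by $\sigma d+\sigma^{-1}h$. We call this \emph{rescaling by $\sigma$}. It has no effect on invertibility.

\begin{prop}\label{invertible}
The parameters $\eta$, $n$ and $M$ can be chosen so that, for all $\kappa\geq1$ and $t\in\R$, the operator $L(\lambda,p,q)+it$ is invertible in each of the following cases:
\begin{enumerate}
\item $\lambda\geq1$ and $(p,q)=(1,0)$;
\item $\lambda=1$ and $\max(p,q)=1$.
\end{enumerate}
\end{prop}

\begin{proof}
It is enough to invert $L^2+t^2$.

In case (1), use the original norm on $E$. By \eqref{uncond} we have $\|\hat T^2-1\|\leq1/100$. Since $-N$ generates a contraction semigroup, $\lambda^2N+\hat T^2+t^2$ is invertible. This operator preserves the degree $k$. The remaining term of \eqref{square} is $\lambda\gamma\omega[\hat T,h]$, which raises the degree. So $L^2+t^2$ is triangular with invertible diagonal.

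In case (2), use the norm $\tn\cdot$ on $E_k\otimes_\pi\X$, and rescale by
$$\sigma=\frac{M}{\sqrt\eta\,n}.$$
Let $\chi'(y)=p^2+q^2\|\xi(y)\|_2^2+t^2$. Since $\max(p,q)=1$, we have $\chi'\geq\chi$. We estimate the terms of $L^2+t^2-(N+\chi')$ on $\EE_k$, using \eqref{uncond} and Proposition \ref{norm}(1),(2).

First, $T^2-1$ is supported in $S$, so
$$\|\hat T^2-1\|\leq3/100.$$
By \eqref{c1}, $\hat c=c(\xi(y))+O(k/M)$. Hence
$$\hat c^2-\|\xi(y)\|_2^2=O(k/M).$$
Conjugation by $U_s$ takes $c(\xi(y))$ to $c(s\xi(s^{-1}y))$. So Proposition \ref{xi}(1) gives
$$\|[\hat T,\hat c]\|\leq3\|T\|\big(\eta+O(k/M)\big).$$
Next, $[\hat T,d]=0$, while \eqref{c4} and Lemma \ref{exterior}(1) give
$$\|[\hat T,\sigma^{-1}h]\|\leq\frac{3\|T\|}\sigma\Big(\frac{2\cdot3M}{16n}+O(1)\Big)\leq2\|T\|\big(\sqrt\eta+O(1/M)\big).$$
By \eqref{c3}, $[\hat c,\sigma^{-1}h]=O(1/M)$. Finally, by \eqref{c2},
$$[\sigma d,\hat c]=-\frac\sigma M\sum_{a\in I}c\big((\partial_a\Xi)(f(y))\big)\,x_*\iota_a+O(k^{3/2}/M).$$
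Apply Proposition \ref{xi}(3) and Lemma \ref{exterior}(2) at each configuration $y$. Since $k\leq M$, we obtain
$$\|[\sigma d,\hat c]\|\leq\frac{3\cdot\eta\sqrt n\cdot\sqrt{ek}}{\sqrt\eta\,n}+O(k/\sqrt M)\leq5\sqrt\eta\,\sqrt{k/n}+O(k/\sqrt M).$$

Choose $\eta$ small in terms of $\|T\|$, then $n$, and then $M$. The sum of the errors is then at most $\frac1{10}(1+k/n)$ on $\EE_k$, for every $k$. By Proposition \ref{norm}(3),
$$\big\|(L^2+t^2)(N+\chi')^{-1}-1\big\|\leq 8/10,$$
so $L^2+t^2$ is invertible.
\end{proof}

\subsection{Reduction to matrices}

We now fix $\eta$, $n$ and $M$. The last parameter, $\kappa$, is used to replace $L+it$ by a matrix over $A$.

Put $z_{a,j}=x_{a,j}-x_*$. The monomials in $x_*$, $z_{a,j}$ and $\psi_{a,j}$ form another $\ell^1$-basis of $E$, with constants that depend only on $n$ and $M$. Let $\Pi$ be the coordinate projection onto those monomials that involve only positions $a$ with $\phi(a)\neq0$. It has finite rank, preserves degrees, and commutes with $D_1:=d+h_1$. Moreover, $\Pi\Pi_0=\Pi_0\Pi=\Pi_0$.

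We will need one more parameter in our family. For $u\in[0,1]$, put
$$L_u=\lambda D+\gamma\big((1-u)P+u\,\Pi_0P\Pi_0\big).$$

\begin{lemma}\label{complement}
If $\kappa$ is large enough, then the compression of $L_u+it$ to $(1-\Pi)\EE$ is invertible for all $\lambda\geq1$, all $p,q,u\in[0,1]$ and all $t\in\R$. Its inverse is uniformly bounded.
\end{lemma}

\begin{proof}
In this proof $C$ denotes constants independent of $\kappa,\lambda,p,q,u,t$. The derivation $D_1^2$ multiplies $z_{a,j}$ and $\psi_{a,j}$ by $1-\phi(a)$ and kills $x_*$. So it is diagonal in the new basis, and its entries on the kernel of $\Pi$ are at least $1$. Also $\|D_1\|\leq C$. It follows that $\|(D_1+it)^{-1}\|\leq C$ on $(1-\Pi)\EE$, for all real $t$.

Rescale by $\sqrt\kappa$. Then $D$ becomes $\sqrt\kappa D_1+h_0/\sqrt\kappa$. The compression therefore differs from $\lambda\sqrt\kappa D_1+it$ by an operator of norm at most $C\lambda$. The inverse of $\lambda\sqrt\kappa D_1+it$ has norm at most $C/(\lambda\sqrt\kappa)$. For large $\kappa$, a Neumann series proves the lemma.
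\end{proof}

Fix such a $\kappa$. With $\Pi'=1-\Pi$, form the Schur complement
$$G(t)=\Pi(L_u+it)\Pi-\Pi L_u\Pi'\big(\Pi'(L_u+it)\Pi'\big)^{-1}\Pi'L_u\Pi.$$
It is an endomorphism of the finitely generated free $A$-module $\Pi\EE=\Pi E\otimes A^m$, so it is a matrix over $A$. It depends continuously on all the parameters. For bounded $\lambda$, the difference $G(t)-it$ is uniformly bounded. Furthermore, $G(t)$ is invertible exactly when $L_u+it$ is.

The linear involution $\gamma\vartheta$ of $\EE$ anticommutes with $L_u$ and commutes with $\Pi$. Hence $\gamma\,\vartheta(G(t))\,\gamma=-G(-t)$. Let $\Omega$ be the diagonal matrix that is $1$ on the even part of $\Pi E$ and $\omega$ on the odd part. Then $\Omega^2=1$ and $\vartheta(\Omega)=\gamma\Omega$. So if $L_u+it$ is invertible for all $t$, the map $t\mapsto\Omega G(t)\Omega$ is admissible. We denote its class by
$$\mathrm{cl}(L_u)\in K_1(\Q[A]).$$
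This class is constant along any path of parameters on which $L_u+it$ stays invertible for all $t$.

\begin{proof}[Proof of Theorem \ref{euler}]
By Proposition \ref{invertible},
\begin{equation}\label{homotopy}
\mathrm{cl}\big(L(\lambda,1,0)\big)=\mathrm{cl}\big(L(1,0,1)\big)\qquad\text{for all }\lambda\geq1.
\end{equation}
The operator $L(1,0,1)=D+\gamma\hat c$ does not involve $T$. We compute the left side for large $\lambda$.

By Lemma \ref{ground}, the spectrum of $D^2$ on $(1-\Pi_0)E$ lies in the open right half-plane. So $D$ has no imaginary spectrum there, and
$$\sup_{t\in\R}\|(\lambda D+it)^{-1}\|\leq C/\lambda\qquad\text{on }(1-\Pi_0)\EE,$$
where $C$ is independent of $\lambda$. Identify $\Pi_0\EE$ with $A^m$. Since $\Pi_0\tau_s\Pi_0=\Pi_0$, the compression of $L_u(\lambda,1,0)$ to this module is $T\omega$. The off-diagonal blocks of $L_u(\lambda,1,0)$ are bounded independently of $\lambda$ and $u$, because $D\Pi_0=\Pi_0D=0$.

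It follows that the Schur complement of $L_u(\lambda,1,0)+it$ on $\Pi_0\EE$ differs from $T\omega+it$ by at most $C/\lambda$, for large $\lambda$. The inverse of $T\omega+it$ is bounded uniformly in $t$. So for large $\lambda$, the operator $L_u(\lambda,1,0)+it$ is invertible for all $u$ and $t$.

At $u=1$ our operator is the direct sum of $T\omega$ on $\Pi_0\EE$ and $\lambda D$ on $(1-\Pi_0)\EE$. The projection $\Pi$ respects this decomposition. Thus \eqref{homotopy} becomes
$$[T\omega+it]+\beta_\lambda=\mathrm{cl}(D+\gamma\hat c),$$
where $\beta_\lambda$ is the class contributed by $\lambda D$ and does not involve $T$.

All of the estimates remain valid, with the same parameters, if $T$ is replaced by the identity matrix. Subtracting the two equations gives
$$[T\omega+it]=[\omega+it]=0.$$
The theorem now follows from Lemma \ref{reduction}.
\end{proof}

\section{Relation with the assembly map}\label{secassembly}

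A $\Gamma$-$C^*$-algebra is \emph{weakly contractible} if it is $KK^H$-equivalent to $0$ for every finite subgroup $H\subseteq\Gamma$; see \cite{MN}. We show that the Euler map is injective for such coefficients. Theorem B is immediate from Theorem \ref{laf} when $\Gamma$ is finite, so we assume that $\Gamma$ is infinite.

\subsection{The algebra of the regular representation}

Consider the algebra of \cite{HKT,HK} associated with the Euclidean space $\R[\Gamma]$:
$$\mathfrak H=\varinjlim_F\mathfrak H_F,\qquad\mathfrak H_F=C_0(\R)\,\hat\otimes\,C_0\big(\R^F,\mathrm{Cliff}(\R^F)\big).$$
Here $F$ runs over the finite subsets of $\Gamma$. The algebra $C_0(\R)$ is graded by parity in forming the tensor product, and the grading is then forgotten. For $F\subseteq F'$, the connecting map sends $f\hat\otimes a$ to
$$f\Big(t+\sum_{g\in F'\setminus F}v_ge_g\Big)\,a,$$
where $t$ is the odd coordinate function on $\R$, the $v_g$ are the coordinates on $\R^{F'}$, and the $e_g$ are the Clifford generators. We use the following form of Bott periodicity. It holds for any linear isometric action and requires no properness.

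\begin{theorem}[{\cite[Section 6]{HK}, see also \cite{HKT}}]\label{bott}
The equivariant homomorphism $C_0(\R)=\mathfrak H_\emptyset\to\mathfrak H$ has a left inverse in $E_\Gamma(\mathfrak H,C_0(\R))$.
\end{theorem}

Evaluation at $v=0$ is compatible with the connecting maps. It defines an equivariant surjection
$$\mathfrak H\to C_0(\R)\,\hat\otimes\,\mathrm{Cliff}(\R[\Gamma])\cong\Q,$$
where the isomorphism sends $f$ to $f(t\omega)$ and $e_g$ to $i\omega c_g$. The composition $C_0(\R)\to\mathfrak H\to\Q$ is the Euler map. Let $J$ be the kernel of $\mathfrak H\to\Q$. All of these algebras are nuclear.

\begin{lemma}\label{ideal}
If $B$ is weakly contractible, then $K_*^\A(J\otimes B)=0$.
\end{lemma}

\begin{proof}
A scalar function of $r=t^2+\|v\|_2^2$ and of the coordinates $v_g$, $g\in F$, is sent by the connecting maps to the function given by the same formula. These functions make $\mathfrak H$ an equivariant $C_0(Z)$-algebra, where
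$$Z=\Big\{(r,v)\in\R\times\R^\Gamma:\sum_gv_g^2\leq r\Big\}$$
has the product topology and is locally compact. The ideal $J$ corresponds to the open set $\{v\neq0\}$. Indeed, $J$ is the closure of the union of the ideals $J\cap\mathfrak H_F$, and the latter consist of the functions that vanish at $v=0$.

For $\delta>0$ and $j\geq1$, let $Z_{\delta,j}$ be the set of points with $r<1/\delta$ that have at least $j$ coordinates with $|v_g|>\delta$. This set is open and invariant, and it is empty for $j>\delta^{-3}$. As $\delta\to0$, the sets $Z_{\delta,1}$ increase to $\{v\neq0\}$.

On $Z_{\delta,j}\setminus Z_{\delta,j+1}$, the set $\{g:|v_g|>\delta\}$ is a locally constant equivariant function of the point. Its values are nonempty finite subsets of $\Gamma$, and these have finite stabilizers. So the corresponding subquotient of $J$ is a direct sum of algebras $\mathrm{Ind}_H^\Gamma B'$ with $H$ finite. We have
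$$(\mathrm{Ind}_H^\Gamma B')\otimes B\cong\mathrm{Ind}_H^\Gamma(B'\otimes B),$$
and this algebra is $KK^\Gamma$-equivalent to $0$. The lemma follows from Theorem \ref{laf} and Lemma \ref{formal}.
\end{proof}

\subsection{Proof of Theorem B}

Suppose first that $B$ is weakly contractible. Consider the maps
$$K_*^\A(C_0(\R)\otimes B)\to K_*^\A(\mathfrak H\otimes B)\to K_*^\A(\Q\otimes B).$$
The first is injective by Theorem \ref{bott} and Lemma \ref{formal}. The second is an isomorphism by Lemma \ref{ideal}. Their composition is zero by Theorem \ref{euler}. Hence $K_*^\A(B)=0$.

Now let $B$ be arbitrary. By Meyer and Nest \cite[Sections 4 and 5]{MN}, there is an exact triangle
$$\Sigma B''\to B'\to B\to B''$$
in $KK^\Gamma$ with the following properties. The algebra $B''$ is weakly contractible, and $K_*^{top}(\Gamma;B'')=0$. The algebra $B'$ lies in the localizing subcategory generated by the algebras induced from finite subgroups.

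Both $K_*^{top}(\Gamma;-)$ and $K_*^\A$ are homological functors that commute with countable direct sums. The map $\mu_\A$ is an isomorphism on the generators of this subcategory, since they are proper. So $\mu_\A^{B'}$ is an isomorphism. Both functors vanish on $B''$, and therefore $\mu_\A^B$ is an isomorphism. \qed

\section{Groups with rapid decay}\label{secRD}

Every group has the unconditional completion $\A_\abs(\Gamma)$ given by the norm
$$\|f\|_\abs=\big\|\,|f|\,\big\|_\red.$$
It satisfies $\|f\|_\red\leq\|f\|_\abs=\|f^*\|_\abs$. Theorems B and \ref{laf} therefore give a description of the Baum--Connes map that makes no reference to $\underline E\Gamma$.

\begin{cor}\label{reformulation}
For every countable group $\Gamma$ and every $\Gamma$-$C^*$-algebra $B$, the isomorphism $\mu^B_{\A_\abs}$ identifies the Baum--Connes assembly map with the map on $K$-theory induced by the inclusion
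$$\A_\abs(\Gamma,B)\to B\rtimes_\red\Gamma.$$
\end{cor}

To compare the two algebras, we use Lafforgue's density lemma.

\begin{lemma}[{\cite[Lemme 1.7.2]{Laf}, see also \cite{Nic}}]\label{density}
Let $A_1\to A_2$ be a contractive homomorphism of Banach algebras with dense image. Suppose that it preserves the spectral radius of every matrix over some dense subalgebra of $A_1$. Then it induces an isomorphism on $K$-theory.
\end{lemma}

The case $\mathcal H=\C$ of the next result is Theorem A. The general case covers the twisted group $C^*$-algebras.

\begin{theorem}\label{main}
Let $\Gamma$ have subexponential decay, and let it act on the algebra $B$ of compact operators on a separable Hilbert space $\mathcal H$. Then the Baum--Connes assembly map with coefficients in $B$ is an isomorphism.
\end{theorem}

\begin{proof}
The action is implemented by a projective unitary representation $g\mapsto u_g$. Fix an orthonormal basis of $\mathcal H$. Consider the finitely supported functions $f:\Gamma\to B$ for which each $f(g)u_g$ is a finite matrix. They form a dense subalgebra of $\A_\abs(\Gamma,B)$.

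Let $f$ be a matrix over this subalgebra, with support $S$. The power $f^r$ is supported in $S^r$. The ranges of all the operators $f^r(g)$ lie in one subspace of finite dimension $l$. Applying the conditional expectation to $f^r(f^r)^*$ and taking the trace gives
$$\sum_g\|f^r(g)\|^2\leq l\,\|f^r\|_\red^2.$$
Now apply \eqref{SD} to the function $g\mapsto\|f^r(g)\|$. For every $\delta>0$ we obtain
$$\|f^r\|_\red\leq\|f^r\|_\abs\leq C\sqrt l\,e^{\delta r}\|f^r\|_\red.$$
So $f$ has the same spectral radius in both algebras. The theorem follows from Lemma \ref{density} and Corollary \ref{reformulation}.
\end{proof}

\begin{cor}
Let $\Gamma$ be a torsion-free group with subexponential decay. Then the only idempotents in $C^*_\red(\Gamma)$ are $0$ and $1$. If $\Gamma$ is also finitely generated, as is assumed in \cite{DG1}, then
$$\mathcal S_*^{geo}(\Gamma,C^*_\red)=0.$$
In particular, every secondary invariant that factors through this group vanishes.
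\end{cor}

\begin{proof}
By Atiyah's $L^2$-index theorem, the canonical trace takes integer values on the range of $\mu_\red$; see \cite{BCH}. By Theorem A this range is all of $K_0(C^*_\red(\Gamma))$. Since the trace is faithful, the first assertion follows. For torsion-free $\Gamma$, the assembly map of \cite{DG1} for the reduced completion is $\mu_\red$. So the second assertion follows from Theorem A and the six-term exact sequence recalled in the introduction.
\end{proof}

\begin{remark}
Theorem A applies, for instance, to every coarse median group of finite rank, since these groups have property (RD) \cite{Bow}; further examples are collected in \cite{Cha}. We do not claim the Baum--Connes conjecture with arbitrary coefficients. The representation $\tau$ acts on an $\ell^1$-space, and the estimate \eqref{uncond} that lets us twist by it has no analogue for the reduced norm. Corollary \ref{reformulation} isolates the comparison that remains to be made.
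\end{remark}

\begin{thebibliography}{99}

\bibitem{Bar} A. R. Barron, \emph{Are Bayes rules consistent in information?}, in: Open Problems in Communication and Computation, Springer, 1987, 85--91.

\bibitem{BCH} P. Baum, A. Connes and N. Higson, \emph{Classifying space for proper actions and $K$-theory of group $C^*$-algebras}, Contemp. Math. 167 (1994), 241--291.

\bibitem{BCG} G. Besson, G. Courtois and S. Gallot, \emph{Entropies et rigidit\'es des espaces localement sym\'etriques de courbure strictement n\'egative}, Geom. Funct. Anal. 5 (1995), 731--799.

\bibitem{Bow} B. H. Bowditch, \emph{Embedding median algebras in products of trees}, Geom. Dedicata 170 (2014), 157--176.

\bibitem{BD} U. Bunke and B. Duenzinger, \emph{$E$-theory is compactly assembled}, preprint, 2024.

\bibitem{Cha} I. Chatterji, \emph{Introduction to the rapid decay property}, Contemp. Math. 691 (2017), 53--72.

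\bibitem{DG1} R. J. Deeley and M. Goffeng, \emph{Realizing the analytic surgery group of Higson and Roe geometrically, Part I: The geometric model}, J. Homotopy Relat. Struct. 12 (2017), 109--142.

\bibitem{DG3} R. J. Deeley and M. Goffeng, \emph{Realizing the analytic surgery group of Higson and Roe geometrically, Part III: Higher invariants}, Math. Ann. 366 (2016), 1513--1559.

\bibitem{GHT} E. Guentner, N. Higson and J. Trout, \emph{Equivariant $E$-theory for $C^*$-algebras}, Mem. Amer. Math. Soc. 148 (2000), no. 703.

\bibitem{HK} N. Higson and G. Kasparov, \emph{$E$-theory and $KK$-theory for groups which act properly and isometrically on Hilbert space}, Invent. Math. 144 (2001), 23--74.

\bibitem{HKT} N. Higson, G. Kasparov and J. Trout, \emph{A Bott periodicity theorem for infinite dimensional Euclidean space}, Adv. Math. 135 (1998), 1--40.

\bibitem{Jol} P. Jolissaint, \emph{Rapidly decreasing functions in reduced $C^*$-algebras of groups}, Trans. Amer. Math. Soc. 317 (1990), 167--196.

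\bibitem{EPT} S. Kunnawalkam Elayavalli, G. Patchell and L. Teryoshin, \emph{Some remarks on decay in countable groups and amalgamated free products}, preprint, 2025.

\bibitem{Laf} V. Lafforgue, \emph{$K$-th\'eorie bivariante pour les alg\`ebres de Banach et conjecture de Baum--Connes}, Invent. Math. 149 (2002), 1--95.

\bibitem{MN} R. Meyer and R. Nest, \emph{The Baum--Connes conjecture via localisation of categories}, Topology 45 (2006), 209--259.

\bibitem{MY} I. Mineyev and G. Yu, \emph{The Baum--Connes conjecture for hyperbolic groups}, Invent. Math. 149 (2002), 97--122.

\bibitem{Nic} B. Nica, \emph{Relatively spectral morphisms and applications to $K$-theory}, J. Funct. Anal. 255 (2008), 3303--3328.

\bibitem{OAI1} OpenAI, \emph{A torsion-free counterexample to reduced Baum--Connes injectivity}, preprint, September 2026, github.com/openai/math.

\bibitem{OAI2} OpenAI, \emph{A torsion-free counterexample to the Kadison--Kaplansky projection conjecture}, preprint, September 2026, github.com/openai/math.

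\bibitem{OAI3} OpenAI, \emph{The $\ell^1$-Bass conjecture for discrete groups}, preprint, October 2026, github.com/openai/math.

\bibitem{OAI4} OpenAI, \emph{The Bass trace conjecture and the characteristic-zero Kaplansky idempotent conjecture}, preprint, September 2026, github.com/openai/math.

\bibitem{RS} G.-C. Rota and W. G. Strang, \emph{A note on the joint spectral radius}, Indag. Math. 22 (1960), 379--381.

\bibitem{YB} Y. Yang and A. Barron, \emph{Information-theoretic determination of minimax rates of convergence}, Ann. Statist. 27 (1999), 1564--1599.

\end{thebibliography}

\end{document}
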